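\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title[Completeness of the elliptic Bethe ansatz]
{Completeness of the Bethe ansatz for the elliptic quantum group
$E_{\tau,\eta}(sl_2)$ and for the eight-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bethe vectors of Felder and Varchenko, together with their derivatives
along the scheme of solutions of the Bethe ansatz equations, span all
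generalized eigenspaces of the transfer matrices of $E_{\tau,\eta}(sl_2)$.
Weights and evaluation points are arbitrary. Only points $2\eta$ of small
finite order are excluded, and for IRF models these are allowed too. For
$\eta$ of infinite order we determine the spectrum of every irreducible highest
weight module, and we identify each eigenspace of the periodic eight-vertex
model, of even or odd length, with a space of solutions of Baxter's equation.
\end{abstract}
\maketitle

\section{Introduction}

The Bethe ansatz attaches an eigenvector of a commuting family of transfer
matrices to each solution of a system of equations. It is called complete if
no eigenvector is missed. For the elliptic quantum group $E_{\tau,\eta}(sl_2)$
the ansatz is due to Felder and Varchenko \cite{FV2}. Here the transfer
matrices are difference operators, and the solutions come in continuous
families. Completeness is established in \cite{FV2} in one example, the
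$q$-deformed Lam\'e equation, for generic $\eta$ and generic eigenvalue.

In the rational case one knows completeness for generic parameters \cite{TV}
and, in terms of Wronskians, for the homogeneous chain \cite{MTV,CLV}. The
elliptic results known to us assume generic parameters. Felder, Tarasov and
Varchenko \cite{FTV} proved completeness of the Bloch eigenfunctions of the
qKZB operators for rational $\eta$ and generic values of the other parameters.
Separation of variables gives the spectrum of antiperiodic IRF models
\cite{FS}, and of the eight-vertex model with twisted boundary conditions or
odd length \cite{NT}, for generic inhomogeneities. For the Gaudin limit see
\cite{ThV}.

The main results of this paper are Theorems \ref{main}, \ref{irr} and
\ref{eight}. After fixing notation in Sect.\ \ref{s2}, we show in Sect.\
\ref{s3} that every generalized eigenfunction is a combination of Bethe vectors
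and of their derivatives along the scheme of solutions. No condition is put on
the weights or on the evaluation points. In Sect.\ \ref{s4} we treat
irreducible modules. We decide which solutions give eigenvalues, we attach a
nonzero eigenfunction to each of them, and we show that these eigenfunctions
span all but finitely many eigenspaces. Sect.\ \ref{s5} concerns
interaction-round-a-face (IRF) models, for which completeness holds for every
$\eta$, including roots of unity.

Sect.\ \ref{s6} is devoted to the periodic eight-vertex model. Baxter
\cite{Ba1} derived his $TQ$-equation under a non-degeneracy assumption, and
discussed completeness in \cite{Ba2}. Recently Jiang, Liu, Miao and Tan
\cite{JLMT} conjectured that, for the homogeneous chain of even length and
generic $\eta$, the spectrum is cut out by the $TQ$-equation and one fusion
condition. They checked this up to length $12$, showed that it is equivalent to
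a Wronskian equation, and announced a proof for a later paper. Theorem
\ref{eight} proves their conjecture for every $\eta$ of infinite order. It also
covers odd lengths and inhomogeneous chains, and it gives the eigenspaces.

Several ingredients come from earlier work. The limit of infinite twist is used
in \cite{TV,FTV}, and the Wronski map in \cite{MTV,ThV}. Singular solutions are
regularized by a twist in \cite{NW}. Linear equations for scalar products
appear in \cite{Ga,BS,SZZ}, and specialization to strings in \cite{FO}. The
product vectors of Sect.\ \ref{s6} are Baxter's \cite{Ba1,TF}, and the extra
terms in \eqref{gauge} are those of the modified Bethe ansatz \cite{BC}.

Three questions are left open. When $2\eta$ has small finite order, we obtain
for general modules only that every eigenvalue is of Bethe type. At roots of
unity the same is all we prove for the eight-vertex model. Finally, we do not
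compute the dimensions of the exceptional eigenspaces in Theorem \ref{irr}.

\section{Modules and Bethe vectors}\label{s2}

Let $\Gamma=\Z+\tau\Z$ with $\operatorname{Im}\tau>0$, and let
$\hbar=2\eta\notin\Gamma$. The \emph{order} of $\hbar$ is its order in
$E=\C/\Gamma$. Let $\theta$ be the odd Jacobi theta function, so that
$\theta(w+1)=-\theta(w)$ and $\theta(w+\tau)=-e^{-\pi i\tau-2\pi iw}\theta(w)$.
We write $f^\pm(w)=f(w\pm\hbar)$. We denote by $\Theta_n(s)$ the space of entire
functions that transform under $\Gamma$ like $\theta(w-s)\theta(w)^{n-1}$, and by
$K$ the field of $\hbar$-periodic meromorphic functions.

We follow the conventions of \cite{FV1,FV2}. Put $q=z+\eta(\Lambda+1)$ and
$p=q-\hbar\Lambda$. The evaluation Verma module $V_\Lambda(z)$ has a basis $e_k$,
$k\ge0$, with $he_k=(\Lambda-2k)e_k$. The entries of its $L$-operator
$L(w,\lambda)=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ are
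\begin{equation}\label{verma}
\begin{aligned}
ae_k&=\frac{\theta(w-q+k\hbar)\,\theta(\lambda+k\hbar)}
{\theta(w-q)\,\theta(\lambda)}\,e_k,\\
be_k&=-\frac{\theta(w-q+(k+1)\hbar+\lambda)\,\theta(\hbar)}
{\theta(w-q)\,\theta(\lambda)}\,e_{k+1},\\
ce_k&=\frac{\theta(w-p-(k-1)\hbar-\lambda)\,\theta((\Lambda+1-k)\hbar)\,
\theta(k\hbar)}{\theta(w-q)\,\theta(\lambda)\,\theta(\hbar)}\,e_{k-1},\\
de_k&=\frac{\theta(w-p-k\hbar)\,\theta(\lambda-(\Lambda-k)\hbar)}
{\theta(w-q)\,\theta(\lambda)}\,e_k .
\end{aligned}
\end{equation}
On a tensor product,
$L=L^{(01)}(w,\lambda-\hbar h^{(2)})L^{(02)}(w,\lambda)$. The operators $a(w),c(w)$
act on functions of $\lambda$ by applying the corresponding matrix to
$\psi(\lambda-\hbar)$, and $b(w),d(w)$ by applying it to $\psi(\lambda+\hbar)$.

Fix $m\ge1$ and complex numbers $z_k,\Lambda_k$ with
$\Lambda_1+\dots+\Lambda_n=2m$. Set
\[
\pp(w)=\prod_{k=1}^n\theta(w-p_k),\qquad \qq(w)=\prod_{k=1}^n\theta(w-q_k).
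\]
By a \emph{highest weight module} we mean a nonzero quotient of the submodule of
$V_{\Lambda_1}(z_1)\otimes\dots\otimes V_{\Lambda_n}(z_n)$ generated by
$v_0=e_0\otimes\dots\otimes e_0$. The irreducible module of this highest weight
is an example. We have
\[
a(w)v_0=v_0,\qquad
d(w)v_0=\frac{\theta(\lambda-2m\hbar)}{\theta(\lambda)}\frac{\pp(w)}{\qq(w)}v_0 .
\]
The two-dimensional quotient of $V_1(z)$ is denoted by $V(z)$. Its $L$-operator
is the dynamical $R$-matrix $R(w-z,\lambda)$. We call
$V(z_1)\otimes\dots\otimes V(z_n)$ a \emph{chain}. For a chain $p_k=z_k$ and
$\qq=\pp^-$. A chain is \emph{nonresonant} if $z_i-z_j\notin\hbar+\Gamma$ for all
$i,j$. The homogeneous chain is nonresonant for every $\hbar$.

Let $W$ be a highest weight module or a chain with $n=2m$. The transfer matrices
$T(w)=a(w)+d(w)$ commute on the $K$-vector space $H$ of meromorphic functions
with values in $W[0]$. They also commute on the space $H_\mu$ of all functions
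$\mu+\hbar\Z\to W[0]$, if $\mu$ is generic, that is, outside a countable set.

For $t\in\C^m$ and $\nu\in\C$ put
\[
\vartheta(w)=\prod_{i=1}^m\theta(w-t_i),\qquad \kappa=e^{\nu\hbar},\qquad
B=\kappa^{-1}\qq\,\vartheta^++\kappa\,\pp\,\vartheta^- .
\]
Let $v=e^{\nu\lambda}\prod_{j=1}^m\theta(\lambda-j\hbar)\,v_0$. By
\cite[Sect.\ 3]{FV2}, the vector
$\kappa^{-m}\prod_i\qq(t_i)\,b(t_1)\cdots b(t_m)v$ is a nonzero constant multiple
of the \emph{Bethe vector} $\Psi=e^{\nu\lambda}\Phi(t;\lambda)$, where
\begin{multline}\label{Phi}
\Phi=\sum_{I_1,\dots,I_n}\ \prod_{k<l}\ \prod_{i\in I_k,\,j\in I_l}
\frac{\theta(t_i-t_j-\hbar)}{\theta(t_i-t_j)}\\
\times\prod_{l=1}^n\prod_{i\in I_l}\Bigl(\theta(t_i-q_l+\lambda_l)
\prod_{k<l}\theta(t_i-q_k)\prod_{k>l}\theta(t_i-p_k)\Bigr)
e_{m_1}\otimes\dots\otimes e_{m_n}.
\end{multline}
The sum runs over the decompositions $\{1,\dots,m\}=I_1\sqcup\dots\sqcup I_n$,
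with $m_l=|I_l|$ and
$\lambda_l=\lambda+\hbar m_l-\hbar\sum_{k>l}(\Lambda_k-2m_k)$. The function $\Phi$
is symmetric in $t$, so it has no poles on the diagonals. In each $t_i$ it
belongs to $\Theta_n(\sum q_k-m\hbar-\lambda)$. The wanted and unwanted terms
computed in \cite[Sect.\ 3]{FV2} add up to
\begin{equation}\label{off}
\qq(w)T(w)\Psi=\frac{B(w)}{\vartheta(w)}\Psi
+\sum_{j=1}^m\frac{B(t_j)}{\prod_{k\ne j}\theta(t_j-t_k)}\,
\frac{\theta(t_j-w+\lambda)}{\theta(t_j-w)\theta(\lambda)}\,\Psi|_{t_j=w}.
\end{equation}

\section{Completeness}\label{s3}

The functions $Q(w)=e^{-\nu w}\vartheta(w)$, taken up to constant factors, form a
complex manifold of dimension $m+1$. Near a given point, choose the roots so that
congruent roots are equal. Then $\nu$ and the elementary symmetric functions of
each cluster of roots are local coordinates, and $\Psi$ is holomorphic in them.
The change $t_i\to t_i+\tau$, $\nu\to\nu+2\pi i$ multiplies $\Psi$ by a unit that
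does not depend on $\lambda$.

The remainders of $B$ on division by $\vartheta$, near the clusters, have $m$
coefficients in all. These define the \emph{Bethe scheme} $Z$, a possibly
non-reduced analytic subspace. For distinct roots its equations are
$B(t_j)=0$, the Bethe ansatz equations of \cite{FV2} with denominators cleared.
On $Z$ the function $\epsilon=\epsilon_Q=B/(\qq\vartheta)$ satisfies Baxter's
equation
\begin{equation}\label{TQ}
\qq\,\epsilon\,Q=\qq\,Q^++\pp\,Q^- .
\end{equation}
It lies in the $n$-dimensional space $\EE$ of functions such that $\qq\epsilon$ is
entire, $\epsilon(w+1)=\epsilon(w)$ and
$\epsilon(w+\tau)=e^{-2\pi im\hbar}\epsilon(w)$.

The sum in \eqref{off} is a contour integral of $B(u)g(u)\,du/\vartheta(u)$ around
the roots, with $g$ holomorphic in $u$ and in the local coordinates. Such a $g$
exists because the symmetric polynomials in the $t_k$, $k\ne j$, are polynomials
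in $t_j$ and in the symmetric polynomials of all roots. Hence the sum lies in the
ideal of $Z$, and
\begin{equation}\label{on}
T(w)\Psi=\epsilon(w)\Psi\quad\text{on the scheme }Z .
\end{equation}

A \emph{distribution} at $Q\in Z$ is a linear form $\ell$ on the local ring
$\OO_{Z,Q}$ that vanishes on a power of the maximal ideal $\mm_Q$. We call
$\ell(\Psi)$ a \emph{derived Bethe vector} at $Q$. It is a linear combination of
partial derivatives of $\Psi$. At a smooth point of a reduced curve, the derived
Bethe vectors are spanned by $\Psi$ and its derivatives along the curve. By
\eqref{on}, $\ell(\Psi)$ is a \emph{generalized eigenfunction}: it is killed by a
power of the ideal generated by the operators $T(w)-\epsilon_Q(w)$.

\begin{thm}\label{main}
Assume one of the following.
\begin{itemize}
\item[(A)] $W$ is any highest weight module, and the order of $\hbar$ is infinite
or larger than $m$.
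\item[(B)] $W$ is a nonresonant chain with $n=2m$, and $\hbar\notin\Gamma$ is
arbitrary.
\end{itemize}
Then the generalized eigenspace of the transfer matrices in $H$ with eigenvalue
$\epsilon$ is spanned over $K$ by the derived Bethe vectors at the points
$Q\in Z$ with $\epsilon_Q=\epsilon$. For generic $\mu$, the same vectors span the
generalized eigenspace in $H_\mu$ over $\C$.
\end{thm}

The idea is to show that the coordinates of $\Psi$ remain linearly independent
after restriction to $Z$. This can be tested at $\kappa=0$. Let
$Z_0\subset S^mE$ be the scheme defined by the condition that $\vartheta$ divides
$\qq\vartheta^+$.

\begin{lemma}\label{sep}
Assume (A) or (B), and let $\lambda$ be generic. If $\xi\in W[0]^*$ and the
function $\langle\xi,\Phi(\,\cdot\,;\lambda)\rangle$ vanishes in the local ring of
$Z_0$ at every isolated point of $Z_0$, then $\xi=0$.
\end{lemma}

This lemma is proved in Sect.\ \ref{s7}.

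\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be the quotient of $\C^m\times\PP^1\ni(t,\kappa)$ by the permutations of
the $t_i$ and by the maps $t_i\mapsto t_i+1$ and
$(t_i,\kappa)\mapsto(t_i+\tau,e^{2\pi i\hbar}\kappa)$. It is a projective
$\PP^1$-bundle over $S^mE$. The condition that $\vartheta$ divides
$\qq\vartheta^++\kappa^2\pp\vartheta^-$ defines a closed subscheme $\hat Z$ of $Y$.
Its part $Z'$ over $\kappa\ne0,\infty$ is the quotient of $Z$ by
$\nu\mapsto\nu+2\pi i/\hbar$. The map $\epsilon:Z'\to\EE$ is meromorphic on
$\hat Z$, hence algebraic. It is proper. Indeed, if $\kappa\to0$ and $t$ converges,
then $\kappa\qq\epsilon\vartheta$ has a nonzero limit, so $\epsilon$ is unbounded.
The case $\kappa\to\infty$ is the same.

Let $N$ be the space of finitely supported sequences $\xi=(\xi_k)_{k\in\Z}$ in
$W[0]^*$, so that $H_\mu$ is the dual of $N$. Put
\[
\hat\xi=e^{-\nu\mu}\langle\xi,\Psi\rangle
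=\sum_k\kappa^k\langle\xi_k,\Phi(t;\mu+k\hbar)\rangle .
\]
All terms transform in the same way under $\Gamma^m$. So the $\hat\xi$ are
sections of one line bundle $\mathcal L$ on $Y$, with poles only at
$\kappa=0,\infty$, and they are algebraic. Let $M=H^0(Z',\mathcal L)$. By
properness $M$ is a finitely generated module over the polynomial ring
$\C[\EE]$. By \eqref{on}, the map $N\to M$, $\xi\mapsto\hat\xi$, turns the
transpose of $T(w)$ into multiplication by $\epsilon(w)$.

We claim that this map is injective. At an isolated point of
$Z_0=\hat Z\cap\{\kappa=0\}$, the $m$ equations of $\hat Z$ and the function
$\kappa$ form a regular sequence. So $\kappa$ is not a zero divisor in the local
ring of $\hat Z$. Suppose that $\hat\xi$ vanishes on $Z'$, and let $k$ be the
smallest index with $\xi_k\ne0$. The germ of $\kappa^{-k}\hat\xi$ on $\hat Z$ is
killed by a power of $\kappa$, so it is zero. Setting $\kappa=0$ contradicts
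Lemma \ref{sep}. Thus $N$ is a $\C[\EE]$-submodule of $M$.

A generalized eigenfunction $\psi\in H_\mu$ is now a linear form on $N$ that
vanishes on $\mm^kN$, where $\mm$ is the maximal ideal of a point
$\epsilon\in\EE$. Let $Z_r\subset Z'$ be the projective subscheme defined by
$\mm^r$, and let $M_r$ be the kernel of $M\to H^0(Z_r,\mathcal L)$. By the
Artin--Rees lemma, $N\cap\mm^lM\subset\mm^kN$ for some $l$. By the theorem on
formal functions \cite[4.1.5, 4.1.7]{EGA}, $M_r\subset\mm^lM$ for some $r$. Hence
$\psi$ is induced by a linear form on the finite-dimensional space
$H^0(Z_r,\mathcal L)$. Choose a closed point on each associated component of
$Z_r$. A section whose jets vanish at all these points is zero. So every linear
form on $H^0(Z_r,\mathcal L)$ is a sum of distributions at these points. This
proves the statement for $H_\mu$.

The chosen points do not depend on $\mu$. So the proof uses only a countable list
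$\psi_1,\psi_2,\dots$ of derived Bethe vectors, the same for all $\mu$. Let
$\psi\in H$ be a generalized eigenfunction. There is an $s$ such that, for
uncountably many $\mu$, the restriction of $\psi$ to $\mu+\hbar\Z$ is a
combination of $\psi_1,\dots,\psi_s$. After discarding some of the $\psi_i$ we may
take them independent over $K$. All Casorati determinants of
$\psi,\psi_1,\dots,\psi_s$ vanish at uncountably many points, hence identically.
Therefore $\psi\in\sum_iK\psi_i$.
\end{proof}

For eigenvalues no condition on the order is needed.

\begin{corollary}
For every $\hbar\notin\Gamma$ and every highest weight module, each eigenvalue of
the transfer matrices on $H$ is $\epsilon_Q$ for some $Q\in Z$.
\end{corollary}

\begin{proof}
Let $\tilde W$ be the whole tensor product of Verma modules. For generic $w_0$ and
$\lambda$, the matrices $a(w_0,\lambda)$ and $d(w_0,\lambda)$ are triangular and
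invertible on $\tilde W[0]$. So a solution of $T(w_0)\psi=x\psi$ on $\mu+\hbar\Z$
is freely determined by two consecutive values, both in $\tilde W$ and in its
subquotients. It follows that an eigenvalue for $W$ is an eigenvalue for
$\tilde W$. It is a joint eigenvalue of commuting matrices of size
$2\dim\tilde W[0]$ that depend continuously on $\mu,\eta,z_k,\Lambda_k$. Hence it
is a limit of eigenvalues for generic parameters. For these $\tilde W$ is a
highest weight module \cite[Theorem 5]{FV1}, and Theorem \ref{main} applies. As in
the proof of properness, the corresponding points $(t,\kappa)$ have a limit point
with $\kappa\ne0,\infty$.
\end{proof}

\section{Irreducible modules}\label{s4}

In this section $\hbar$ has infinite order, and $W$ is an irreducible highest
weight module or a nonresonant chain with $n=2m$. Then the multiples of $v_0$ are
the only vectors killed by all $c(w)$. For irreducible modules this is
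\cite[Theorem 1]{FV1}, and for chains it is Lemma \ref{sing} below. So
$\psi\in H$ is determined by the symmetric function $F_\psi$ of $u_1,\dots,u_m$
defined by
\[
\bigl(c(u_1)\cdots c(u_m)\psi\bigr)(\lambda+m\hbar)
=F_\psi(u;\lambda)\prod_{j=0}^m\theta(\lambda-j\hbar)\;v_0 .
\]
We call $\psi$ a \emph{Bloch function} with multiplier
$\chi=(\chi_1,\chi_\tau)$ if the shifts of $\lambda$ by $1$ and by $\tau$ multiply
$\theta(\lambda)F_\psi$ by $\chi_1$ and by $\chi_\tau e^{2\pi i\sum u_j}$. Let
$\rho(\psi)$ be the residue of $F_\psi$ at $\lambda=m\hbar$, and put
\[
\sigma=\prod_{i=1}^m\pp(t_i).
\]
The next two lemmas are proved in Sect.\ \ref{s7}.

\begin{lemma}\label{pole}
If $\psi\ne0$ is a Bloch eigenfunction, then $F_\psi$ has a simple pole at
$\lambda=m\hbar$, and $\rho(\psi)$ is a nonzero constant.
\end{lemma}

\begin{lemma}\label{res}
For all $t$ and $\nu$, the Bethe vector $\Psi$ is a Bloch function with multiplier
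$\chi_Q=(e^\nu,e^{\nu\tau-2\pi i\sum t_i})$. The function $F_\Psi$ has at most a
simple pole at $\lambda=m\hbar$, and $\rho(\Psi)=C\kappa^m\sigma$ with a constant
$C\neq0$.
\end{lemma}

We call $Q\in Z$ \emph{admissible} if the germ of $\sigma$ in $\OO_{Z,Q}$ is not
zero. This holds if $\sigma(Q)\ne0$, and more generally if $Q$ is a limit of
solutions with $\sigma\ne0$. For admissible $Q$ we have
$\sigma\notin\mm_Q\sigma$, so there is a distribution $\ell$ with $\ell(\sigma)=1$
and $\ell(\mm_Q\sigma)=0$. We set $\psi_Q=\ell(\Psi)$. If $\sigma(Q)\ne0$, then
$\psi_Q$ is the Bethe vector divided by $\sigma(Q)$.

\begin{thm}\label{irr}
\begin{itemize}
\item[(i)] For admissible $Q$, the function $\psi_Q$ does not depend on $\ell$. It
is a nonzero Bloch eigenfunction with eigenvalue $\epsilon_Q$ and multiplier
$\chi_Q$. The spectrum of the transfer matrices on $H$ consists exactly of these
$\epsilon_Q$.
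\item[(ii)] Every Bloch eigenfunction is a constant multiple of some $\psi_Q$. It
is determined up to a factor by its eigenvalue and its multiplier.
\item[(iii)] All but finitely many eigenspaces in $H$ have a basis over $K$
consisting of one or two of the $\psi_Q$. There is no exception unless
$\pp/\qq=f/f^-$ for a theta function $f$ of degree $2m$.
\end{itemize}
\end{thm}

We first record two facts. A meromorphic function with a non-discrete group of
periods is constant. Applying this to $k'/k$ and to $k'$, we get the following for
$0\ne k\in K$.
\begin{itemize}
\item[($*$)] If $k$ is multiplied by constants under $\Gamma$, it is a multiple of
$e^{2\pi ij\lambda/\hbar}$ with $j\in\Z$. If $k$ changes by additive constants
under $2\Gamma$, it is constant.
\end{itemize}
Call two multipliers \emph{equivalent} if their ratio is the multiplier of such an
exponential. The shift $\nu\to\nu+2\pi ij/\hbar$ preserves $Z$, $\epsilon_Q$ and
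admissibility, and moves $\chi_Q$ through its class.
\begin{itemize}
\item[($**$)] Let the two shifts act on $f_1,\dots,f_r$ by constant triangular
matrices. If a nonzero Bloch function $f$ lies in $\sum Kf_i$, its multiplier is
equivalent to one of the diagonal multipliers.
\end{itemize}
Indeed, take the least $j$ with $f\in\sum_{i\le j}Kf_i$, and apply ($*$) to the
coefficient of $f_j$.

\begin{proof}[Proof of Theorem \ref{irr}]
Let $Q\in Z$. Consider the functions $\ell(\Psi)$, where $\ell$ is a linear form on
$\OO_{Z,Q}/(\sigma,\mm_Q^k)$. They form a finite-dimensional space. The transfer
matrices and the two shifts act on it through multiplication of $\ell$ by
$\epsilon(w)$, $\chi_1$ and $\chi_\tau$, so they commute. If the space were not
zero, it would contain a Bloch eigenfunction. By Lemma \ref{res} this function
would have $\rho=0$, against Lemma \ref{pole}. Since $k$ is arbitrary, we conclude
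that
\begin{equation}\label{div}
\Psi(\lambda)\in\sigma\,\OO_{Z,Q}\otimes W[0].
\end{equation}

If $Q$ is not admissible, all derived Bethe vectors at $Q$ are therefore zero. If
$Q$ is admissible, \eqref{div} shows that $\psi_Q$ does not depend on $\ell$, and
that $\epsilon(w)$ and $\chi$ act on it by their values at $Q$. Also
$\rho(\psi_Q)\ne0$ by Lemma \ref{res}. Together with Theorem \ref{main} this gives
(i).

By Lemma \ref{pole}, $\rho$ embeds the space of Bloch eigenfunctions with given
eigenvalue and multiplier in $\C$. By Theorem \ref{main} and ($**$), if this space
is not zero, the eigenvalue and the multiplier are those of an admissible $Q$.
This gives (ii).

For (iii), suppose first that the differential of $\epsilon:Z\to\EE$ is injective
at every point over a given eigenvalue. Choose admissible points $Q_1,Q_2,\dots$
over it, one in each orbit of $\nu\to\nu+2\pi i/\hbar$. Their multipliers are
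inequivalent. Otherwise two of them, suitably shifted, would span a line in $Z$ on
which $\epsilon$ is constant. By ($**$) the $Q_i$ are independent over $K$, and so
are the $\psi_{Q_i}$. Since \eqref{TQ} has order two, there are at most two of
them.

Let $D_i$ be the space of restrictions to $\sigma\OO_{Z,Q_i}$ of the distributions
at $Q_i$. By \eqref{div} and Theorem \ref{main}, the $\C[\EE]$-module
$\bigoplus_iK\otimes D_i$ maps onto the generalized eigenspace. The maximal ideal
$\mm$ of the eigenvalue generates $\mm_{Q_i}$. So the part of $D_i$ killed by $\mm$
is a line, and it maps to $\C\psi_{Q_i}$. Thus our map is injective on the part
killed by $\mm$, hence injective. The eigenspace is therefore
$\bigoplus_iK\psi_{Q_i}$.

Now suppose that $d\epsilon$ kills a nonzero tangent vector at $Q$. This gives a
second entire solution $\dot Q$ of \eqref{TQ}, such that $\dot Q/Q$ is not constant
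and changes by additive constants under $\Gamma$. By ($*$), the Wronskian
\[
f=\Wr(Q,\dot Q)=Q^+\dot Q-Q\dot Q^+
\]
is not zero. It is a theta function of degree $2m$, and $\qq f=\pp f^-$. By ($*$),
this equation determines the multiplier of $f$ up to equivalence. So it determines
the class of $\chi_Q^2$, and only finitely many classes of $\chi_Q$ can occur. The
points of $Z$ with a fixed multiplier form a closed subvariety of $\PP^{m-1}$, on
which $\epsilon$ takes finitely many values.
\end{proof}

\section{Interaction-round-a-face models}\label{s5}

For a chain, the operator $T(w)$ on $H_\mu$ is the row-to-row transfer matrix of
the periodic IRF model \cite[Sect.\ 5]{FV2}. Case (B) of Theorem \ref{main} thus
says that the Bethe ansatz for this model is complete for every
$\hbar\notin\Gamma$, in particular in the homogeneous case. For rational $\hbar$
this includes the cyclic models, whose states are the periodic elements of
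$H_\mu$. The following lemma was used above and is needed again in the next
section. The length $n$ may be odd.

\begin{lemma}\label{sing}
Let $\lambda\notin\hbar\Z+\Gamma$. In a nonresonant chain, a vector $x$ with
$c(w,\lambda)x=0$ for all $w$ is a multiple of $v_0$.
\end{lemma}

\begin{proof}
We use induction on $n$, and mark by a prime the objects belonging to the first
$n-1$ factors. Write $x=x_0\otimes e_0+x_1\otimes e_1$. The two components of
$c(w,\lambda)x=0$ give $c'(w,\lambda+\hbar)x_1=0$ and
\[
c'(w,\lambda-\hbar)x_0+
\frac{\theta(w-z_n-\lambda)\theta(\hbar)}{\theta(w-z_n-\hbar)\theta(\lambda)}\,
d'(w,\lambda-\hbar)x_1=0 .
\]
So $x_1$ is a multiple of $v_0'$. Multiply the displayed equation by $\qq'(w)$. The
first term becomes entire. The second has a pole at $w=z_n+\hbar$ unless $x_1=0$,
because $\pp'(z_n+\hbar)\ne0$. Hence $x_1=0$, and $x_0$ is a multiple of $v_0'$.
\end{proof}

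\section{The eight-vertex model}\label{s6}

In this section $n\ge1$ is arbitrary, $\pp=\prod_j\theta(w-z_j)$, $\qq=\pp^-$, and
$\EE$ is defined as before with $m=n/2$. Let
\[
\varphi(z)=\Bigl(\sum_{j\in\Z+1/2}e^{2\pi i(j^2\tau+jz)},\
\sum_{j\in\Z}e^{2\pi i(j^2\tau+jz)}\Bigr)
=\bigl(\theta_1(z+\tfrac12),\theta_0(z+\tfrac12)\bigr).
\]
Baxter's $R$-matrix is
\[
R_{8V}(z)=\begin{pmatrix}r_1&0&0&r_4\\0&r_2&r_3&0\\0&r_3&r_2&0\\r_4&0&0&r_1
\end{pmatrix},
\]
\begin{align*}
r_1&=\frac{\theta_0(z)\theta_0(\hbar)}{\theta_0(z-\hbar)\theta_0(0)},&
r_2&=\frac{\theta_1(z)\theta_0(\hbar)}{\theta_1(z-\hbar)\theta_0(0)},\\
r_3&=-\frac{\theta_0(z)\theta_1(\hbar)}{\theta_1(z-\hbar)\theta_0(0)},&
r_4&=-\frac{\theta_1(z)\theta_1(\hbar)}{\theta_0(z-\hbar)\theta_0(0)}.
\end{align*}
The transfer matrices
$T_{8V}(w)=\tr_0R_{8V}^{(01)}(w-z_1)\cdots R_{8V}^{(0n)}(w-z_n)$ commute on
$(\C^2)^{\otimes n}$.

Let $J_1=\left(\begin{smallmatrix}-1&0\\0&1\end{smallmatrix}\right)$ and
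$J_\tau=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The matrix
$R_{8V}$ commutes with $J_\gamma\otimes J_\gamma$ for $\gamma=1,\tau$. The shift
$z\to z+\gamma$ conjugates it by $J_\gamma$ in either factor, with an extra scalar
$e^{-\pi i\hbar}$ for $\gamma=\tau$. Hence $T_{8V}$ commutes with
$J_\gamma^{\otimes n}$, and its eigenvalues lie in $\EE$. The spectrum does not
change if the $z_j$ are shifted by lattice vectors with sum zero. For nonresonant
points it does not change under permutations, by the Yang--Baxter equation.

For $\xi\in(\C^2)^{\otimes n}$ define
\begin{equation}\label{Qxi}
Q_\xi(w)=\Bigl\langle\bigotimes_{j=1}^n\varphi\bigl(w-z_j+(n-2j)\eta\bigr),\
\xi\Bigr\rangle .
\end{equation}
Put $U_1f(w)=f(w+1)$ and
$U_\tau f(w)=e^{\pi i(nw-\sum z_j-n\eta+n\tau/2)}f(w+\tau)$. Then
$U_1U_\tau=(-1)^nU_\tau U_1$ and $U_\gamma Q_\xi=Q_{J_\gamma^{\otimes n}\xi}$. So
$Q_\xi$ lies in the $2n$-dimensional space $\QQ$ of entire functions fixed by
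$U_1^2$ and $U_\tau^2$. For $n=2m$, the joint eigenvectors of $U_1,U_\tau$ in $\QQ$
are the functions $e^{-\nu w}\vartheta(w)$ with $m$ roots that obey Baxter's sum
rule.

\begin{thm}\label{eight}
Let $\hbar$ have infinite order and let $z_1,\dots,z_n$ be nonresonant. A function
$\epsilon\in\EE$ is an eigenvalue of $T_{8V}$ if and only if
\begin{itemize}
\item[(a)] Baxter's equation \eqref{TQ} has a nonzero solution in $\QQ$, and
\item[(b)] the function $\epsilon_2=\qq\,(\epsilon\,\epsilon^+-\pp^+/\pp)$ is
entire.
\end{itemize}
In this case $\xi\mapsto Q_\xi$ is an isomorphism from the eigenspace onto the
space of solutions of \eqref{TQ} in $\QQ$. Its dimension is at most two, and is
exactly two for odd $n$.
\end{thm}

For even $n$ and $z_j=0$, conditions (a) and (b) are the $Q$-system of
\cite{JLMT}. We begin with the injectivity.

\begin{proposition}\label{inj}
Under the assumptions of the theorem, let $\xi\ne0$ be a common eigenvector with
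eigenvalue $\epsilon$. Then $Q_\xi$ is a nonzero solution of \eqref{TQ}.
\end{proposition}

\begin{proof}
The function $\varphi$ is even, and $\det(\varphi(x),\varphi(x'))$ is a nonzero
constant times $\theta(\frac{x+x'}2)\theta(\frac{x-x'}2)$. Let $G(y,\lambda)$ be
the matrix with rows $\varphi(\lambda+y)$ and $\varphi(\lambda-y)$. Baxter's
vertex-IRF relation \cite{Ba1}, \cite[Sect.\ 6]{FV2} reads
\begin{multline*}
G(y,\lambda-\hbar h^{(2)})^{(1)}G(y',\lambda)^{(2)}R_{8V}(y-y')\\
=R(y-y',\lambda)\,G(y',\lambda-\hbar h^{(1)})^{(2)}G(y,\lambda)^{(1)} .
\end{multline*}
Fix a generic $x\in\C$ and put
\[
G_n(\lambda)=G\bigl(z_1-x,\lambda-\hbar\textstyle\sum_{k>1}h^{(k)}\bigr)^{(1)}
\cdots G(z_n-x,\lambda)^{(n)} .
\]
This matrix is invertible for generic $\lambda$. The function $\psi=G_n\xi$ takes
values in the chain. Its coordinates, indexed by spins $\alpha_j=\pm1$, are
\[
\psi_\alpha(\lambda)=\Bigl\langle\bigotimes_j\varphi\Bigl(\lambda
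-\hbar\sum_{k>j}\alpha_k+\alpha_j(z_j-x)\Bigr),\ \xi\Bigr\rangle .
\]
In particular $\psi_{-\alpha}(-\lambda)=\psi_\alpha(\lambda)$, and the coordinate of
weight $n$ is $Q_\xi(n\eta+x-\lambda)$.

Let $y=w-x$, and let $L_{8V}$ be the product under the trace in $T_{8V}(w)$.
Applying the vertex-IRF relation $n$ times gives
\[
G(y,\lambda-\hbar h)^{(0)}G_n(\lambda)L_{8V}
=L(w,\lambda)\,G_n(\lambda-\hbar h^{(0)})\,G(y,\lambda)^{(0)} .
\]
Multiply by the inverse of the first factor and take the trace over the space
$0$. The entries of $G(y,\lambda)G(y,\lambda-\hbar h)^{-1}$ are given by Cramer's
rule, and we obtain
\begin{multline}\label{gauge}
\theta(y)\theta(\lambda-\hbar h)\,\epsilon(w)\psi
=\theta(\lambda-\eta h)\bigl[\theta(y+\eta h)a(w)+\theta(y-\eta h)d(w)\bigr]\psi\\
+\theta(\eta h)\bigl[\theta(\lambda-\eta h-y)b(w)
-\theta(\lambda-\eta h+y)c(w)\bigr]\psi .
\end{multline}
Take the component of weight $n$, to which $b(w)$ does not contribute. At
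$\lambda=n\eta-y$ the coefficient of $c(w)$ vanishes, and what remains is
\eqref{TQ} for $Q_\xi$.

Suppose that $Q_\xi=0$, so that the component of $\psi$ of weight $n$ vanishes.
Assume that the components of weight larger than $k$ vanish, where $0\le k<n$ and
$k\equiv n$ mod $2$. Since $\theta(\eta(k+2))\ne0$, the part of \eqref{gauge} of
weight $k+2$ says that all $c(w)$ kill the component of weight $k$. By Lemma
\ref{sing} this component is zero. So all components of weight $\ge0$ vanish, and
the others vanish by the symmetry $\alpha\to-\alpha$. Hence $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eight}]
\emph{Necessity.} Condition (a) follows from Proposition \ref{inj}. For (b), assume
first that the $z_j$ are distinct modulo $\Gamma$. The matrix $R_{8V}(0)$ is the
flip $P$, and the residue of $R_{8V}$ at $\hbar$ is
$(1-P)\theta(\hbar)/\theta'(0)$. Moreover
$\tilde R_{8V}(z+\hbar)R_{8V}(z)=\theta(z+\hbar)/\theta(z)$, where the tilde is the
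map $X\mapsto\tr X-X$ in the first factor. So $T_{8V}(z_k)$ is a product of $n-1$
$R$-matrices, and the residue of $T_{8V}$ at $z_k+\hbar$ is a multiple of the
reversed product of the corresponding $\tilde R_{8V}$. This gives the well-known
identity
\[
(\qq T_{8V})(z_k+\hbar)\,T_{8V}(z_k)=\pp(z_k+\hbar).
\]
It says that $\qq(T_{8V}T_{8V}^+-\pp^+/\pp)$ is entire. By continuity this remains
true for all $z_j$.

\emph{The Wronski map.} We keep $\sum z_j$ fixed. For even $n=2m$, let
$\mathcal S$ be one of the four joint eigenspaces of $U_1,U_\tau$ in $\QQ$. It has
dimension $m$. For $0\ne Q\in\mathcal S$, the entire functions $\tilde Q$ such that
$\tilde Q/Q$ changes by additive constants under $\Gamma$ form the space
$\mathcal S\oplus\C\,dQ/dw\oplus\C\,wQ$. Let $X$ be the set of such pairs
$(Q,\tilde Q)$ with $\tilde Q\notin\C Q$, modulo rescaling both functions
separately and adding multiples of $Q$ to $\tilde Q$. It is a $\PP^m$-bundle over
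$\PP^{m-1}$. For odd $n$, let $\mathcal S$ be the $n$-dimensional fixed space of
$U_1$ in $\QQ$. Put $X=\PP(\mathcal S)$ and $\tilde Q=U_\tau Q$.

In both cases $X$ is a connected compact manifold of dimension $n-1$. The Wronskian
$\Wr(Q,\tilde Q)$ lies in $\Theta_n(\sum z_j)$, and it is not zero by ($*$). So it
defines a holomorphic map $\pi:X\to\PP^{n-1}$. If $\Wr(Q,\tilde Q)=\pp$, then $Q$
and $\tilde Q$ solve \eqref{TQ} with
\[
\epsilon=\epsilon_{Q,\tilde Q}=(Q^+\tilde Q^--Q^-\tilde Q^+)/\qq .
\]
Every solution $f\in\QQ$ is then a constant combination of $Q$ and $\tilde Q$. To
see this, write $f=k_1Q+k_2\tilde Q$ with $k_i\in K$, and apply $U_1^2$ and
$U_\tau^2$. By ($*$), first $k_2$ and then $k_1$ is constant.

\emph{Every solution has a partner.} Let $\epsilon\in\EE$ satisfy (b), and let
$0\ne Q\in\mathcal S$ solve \eqref{TQ}. We show that $Q$ belongs to a point of $X$
over $\pp$. For odd $n$, the function $U_\tau Q$ also solves \eqref{TQ}. So
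$\Wr(Q,U_\tau Q)/\pp$ is elliptic and $\hbar$-periodic, hence constant.

For even $n$ we must solve $g-g^+=r$, where $r=\pp/(QQ^+)$ is elliptic, in such a
way that $\tilde Q=gQ$ is entire. Consider an orbit $w_0+\hbar\Z$ in $E$ that
contains a root of $Q$. Solve the equation in germs along this orbit, with $g$
holomorphic at $w_0+j\hbar$ for $j\ll0$. Then $f=gQ$ solves \eqref{TQ}, and
therefore also
\[
\qq(w)f(w+2\hbar)=\epsilon_2(w)f(w)-(\qq\epsilon)(w+\hbar)f(w-\hbar).
\]
By nonresonance, $\qq$ does not vanish at two consecutive points of the orbit. So
this equation and \eqref{TQ} show inductively that $f$ is holomorphic along the
whole orbit. Thus $g$ has finitely many poles, bounded by the divisor of $Q$. Take
a combination $g_0$ of translates of $\theta'/\theta$ and of its derivatives that
has these principal parts, for all such orbits. Then $g_0-g_0^+-r$ is elliptic and
entire, hence constant. Adding a multiple of $w$ to $g_0$ gives the required
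solution.

\emph{Every pair gives an eigenvector.} Let $\Omega\subset\PP^{n-1}$ be the Zariski
open set where the $z_j$ are nonresonant and distinct modulo $\Gamma$. Over $\Omega$
the $z_j$ are local holomorphic functions, and the spectrum does not depend on
their choice. So the points of $\pi^{-1}\Omega$ for which $\epsilon_{Q,\tilde Q}$ is
an eigenvalue form a closed analytic subset. This subset maps onto $\Omega$.
Indeed, for each choice of the $z_j$ there is a common eigenvector in the
eigenspace of the $J_\gamma^{\otimes n}$ corresponding to $\mathcal S$. By
necessity and the previous step, it gives a point of $X$. Now $\pi^{-1}\Omega$ is a
connected manifold of dimension $n-1$, so a proper analytic subset has an image of
measure zero. Hence $\epsilon_{Q,\tilde Q}$ is an eigenvalue on all of
$\pi^{-1}\Omega$.

Let $(Q,\tilde Q)$ be any point of $X$ over our nonresonant $z$. Approximate it by
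points $(Q_i,\tilde Q_i)$ of $\pi^{-1}\Omega$ with $\tilde Q_i\notin\mathcal S$,
lying over parameters that tend to $z$. For these points, the solutions of
\eqref{TQ} in $\mathcal S$ are the multiples of $Q_i$. For even $n$ there is no
other solution in $\QQ$. For odd $n$ we can choose an eigenvector fixed by
$J_1^{\otimes n}$. In both cases there are eigenvectors $\xi_i$ of norm one with
$Q_{\xi_i}\in\C Q_i$. A limit point $\xi$ is an eigenvector with eigenvalue
$\epsilon_{Q,\tilde Q}$, and $Q_\xi\in\C Q$. By Proposition \ref{inj},
$Q_\xi\neq0$.

Finally, the space of solutions in $\QQ$ is stable under $U_1$ and $U_\tau$. For
even $n$ it is the sum of its intersections with the four spaces $\mathcal S$. For
odd $n$ it is the sum of its intersection with $\mathcal S$ and of the image of
this intersection under $U_\tau$. So, under (b), every solution in $\QQ$ is of the
form $Q_\xi$. The statement on dimensions follows, since the solutions lie in the
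span of $Q$ and $\tilde Q$.
\end{proof}

\begin{corollary}
For all $n$, all $\hbar\notin\Gamma$ and all $z_1,\dots,z_n$, every eigenvalue of
$T_{8V}$ satisfies Baxter's equation \eqref{TQ} with a nonzero $Q\in\QQ$.
\end{corollary}

\begin{proof}
The eigenvalue is a limit of eigenvalues for parameters as in Theorem \ref{eight}.
Normalize the corresponding solutions and take a limit point.
\end{proof}

\section{Proofs}\label{s7}

It remains to prove Lemmas \ref{sep}, \ref{pole} and \ref{res}.

\begin{proof}[Proof of Lemma \ref{sep}, case (A)]
Write $Z_0=Z_0(\qq,m)$. If $t$ is a root of a point of $Z_0$, then either
$\qq(t)=0$ or $t+\hbar$ is also a root. Since $\hbar$ has order larger than $m$, all
roots are of the form $q_k-j\hbar$ with $0\le j<m$. So $Z_0$ is finite.

For generic $\lambda$ the vectors $\Phi(t;\lambda)$ span $W[0]$, because $W$ is a
highest weight module. So it suffices to prove the following statement, for all
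$n,m\ge0$. Let $F$ be a symmetric function of $m$ variables that lies in
$\Theta_n(s)$ in each variable, where $s-\sum q_k\notin\hbar\Z+\Gamma$. If $F$
vanishes on the scheme $Z_0(\qq,m)$, then $F=0$.

We use induction on $n+m$. The case $m=0$ is clear, and so is the case $n=0$,
since then $\Theta_0(s)=0$. Write $\qq=\theta(w-q_1)\qq_1$ and
$\qq_2=\theta(w-q_1+\hbar)\qq_1$. Adding the root $q_1$ maps the scheme
$Z_0(\qq_2,m-1)$ into $Z_0(\qq,m)$. By induction $F|_{t_m=q_1}=0$. Hence
$F=F_1\prod_i\theta(t_i-q_1)$, where $F_1$ lies in $\Theta_{n-1}(s-q_1)$ in each
variable.

Near a point of $Z_0(\qq_1,m)$, the functions of $w$ modulo $\vartheta$ form a free
module of rank $m$. Let $f$ and $g$ be the coordinate vectors of $\qq\vartheta^+$
and $\qq_1\vartheta^+$ in it. Then $f=Cg$, where $C$ is multiplication by
$\theta(w-q_1)$, and $\det C=\prod_i\theta(t_i-q_1)$. Both $f$ and $g$ have an
isolated zero. By the transformation law for local residues
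\cite[Ch.\ 5, \S1]{GH}, for every germ $u$ we have
\[
\operatorname{Res}\frac{uF_1\,\omega}{g_1\cdots g_m}
=\operatorname{Res}\frac{uF\,\omega}{f_1\cdots f_m}=0,
\]
where $\omega$ is a local volume form. By the local duality theorem (loc.\ cit.),
$F_1$ lies in the ideal of $g_1,\dots,g_m$. So $F_1$ vanishes on $Z_0(\qq_1,m)$, and
$F_1=0$ by induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sep}, case (B)]
Choose representatives of the $q_k$ modulo $\Gamma$ so that congruent points are
equal. Let $F=\langle\xi,\Phi\rangle$ and $\Delta=\prod_{i<j}\theta(t_i-t_j)$. Near
a point of $\{q_1,\dots,q_n\}^m$, nonresonance implies that $\vartheta^+$ is
invertible modulo $\vartheta$. There $Z_0$ is given by the condition that
$\vartheta$ divides $\qq$, so its points are isolated. By Lagrange interpolation,
the equations of $Z_0$ multiplied by $\Delta$ lie in the ideal of
$\qq(t_1),\dots,\qq(t_m)$. So $\Delta F$ lies in this ideal.

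Let $\partial_l$ be the divided difference at the nodes $q_1,\dots,q_l$. It kills
the multiples of $\prod_{k\le l}\theta(t-q_k)$. It sends
$g(t)\prod_{k<l}\theta(t-q_k)$ to a fixed nonzero multiple of $g(q_l)$. For
$J=(j_1<\dots<j_m)$ put
$\partial_J=\partial_{j_1}\otimes\dots\otimes\partial_{j_m}$. Then
$\partial_J(\Delta F)=0$.

Let $\Phi_I$ be the coordinate of $\Phi$ with $e_1$ in the places
$I=(i_1<\dots<i_m)$. By \eqref{Phi}, $\partial_J(\Delta\Phi_I)=0$ unless
$j_a\ge i_a$ for all $a$. For $J=I$ only one term of \eqref{Phi} contributes. It is
a nonzero multiple of
\[
\prod_{a<b}\theta(q_{i_a}-q_{i_b}-\hbar)\prod_{l\in I}
\Bigl(\theta(\lambda_l)\prod_{k>l}\theta(q_l-p_k)\Bigr),
\]
which is not zero for nonresonant $z$ and $\lambda\notin\hbar\Z+\Gamma$. So the
matrix $\partial_J(\Delta\Phi_I)$ is triangular and invertible, and $\xi=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pole}]
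We first derive an equation for $F_\psi$. By the relations of the operator algebra
\cite[Sect.\ 3]{FV1}, the $c(u)$ commute, $c(u)f(\lambda,h)=f(\lambda-\hbar,h-2)c(u)$,
and
\begin{align*}
c(u)a(w)&=r(u-w,\lambda-\hbar h)\,a(w)c(u)-s(w-u,\lambda-\hbar h)\,a(u)c(w),\\
c(u)d(w)&=r(w-u,\lambda)\,d(w)c(u)+s(w-u,\lambda)\,d(u)c(w),
\end{align*}
where
\[
r(t,\lambda)=\frac{\theta(t-\hbar)\theta(\lambda)}{\theta(t)\theta(\lambda-\hbar)},
\qquad
s(t,\lambda)=\frac{\theta(t+\lambda)\theta(\hbar)}{\theta(t)\theta(\lambda-\hbar)}.
\]
For variables $u_0,\dots,u_k$ put
\[
C_j^\pm(y)=\frac{\theta(u_0-u_j+y)\,\theta(\pm\hbar)}{\theta(u_j-u_0\pm\hbar)}
\prod_{i\ne j}\frac{\theta(u_j-u_i\pm\hbar)}{\theta(u_j-u_i)} .
\]
With $y=\lambda-\hbar h+(k-1)\hbar$ in the first line and $y=\lambda-(k-1)\hbar$ in
the second, we have
\begin{align*}
c(u_1)\cdots c(u_k)a(u_0)&=\frac1{\theta(y-k\hbar)}
\sum_{j=0}^kC_j^+(y)\,a(u_j)\prod_{i\ne j}c(u_i),\\
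c(u_1)\cdots c(u_k)d(u_0)&=\frac{\theta(y+(k-1)\hbar)}{\theta(y)\theta(y-\hbar)}
\sum_{j=0}^kC_j^-(y)\,d(u_j)\prod_{i\ne j}c(u_i).
\end{align*}
This follows by induction on $k$, multiplying on the left by $c(u_{k+1})$. The terms
with $j\le k$ acquire one factor $r$. The term with $j=k+1$ is given by the residue
theorem for the elliptic function
\[
z\mapsto\frac{\theta(u_0-z+y)}{\theta(z-u_0\pm\hbar)}\,
\frac{\theta(z-u_{k+1}+y\mp k\hbar)}{\theta(z-u_{k+1})}
\prod_{i=0}^k\frac{\theta(z-u_i\pm\hbar)}{\theta(z-u_i)} .
\]
Take $k=m$ and apply both formulas to an eigenfunction $\psi$. Write $F=F_\psi$, and
let $\hat u_j$ be the list $u_0,\dots,u_m$ with $u_j$ omitted. We get
\begin{multline}\label{FE}
\theta(\lambda)\epsilon(u_0)F(\hat u_0;\lambda)
=\sum_{j=0}^mC_j^+(\lambda-\hbar)F(\hat u_j;\lambda-\hbar)\\
+\sum_{j=0}^mC_j^-(\lambda+\hbar)\frac{\pp(u_j)}{\qq(u_j)}F(\hat u_j;\lambda+\hbar).
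\end{multline}
The coefficients of this equation are entire in $\lambda$.

The poles of $F$ in $\lambda$ lie in a discrete set that does not depend on $u$. The
Laurent coefficients at these poles are holomorphic where $\prod\qq(u_i)\ne0$. If
$\psi\ne0$ is a Bloch function, the set of poles is $\Gamma$-invariant. It is not
empty, since $\theta(\lambda)F$ has as many zeros as poles on $E$. As $\hbar$ has
infinite order, there is a pole $\lambda_0$ such that $\lambda_0+\hbar$ and
$\lambda_0+2\hbar$ are not poles. By \eqref{FE},
$\sum_jC_j^+(\lambda)F(\hat u_j;\lambda)$ is regular at $\lambda_0$. Exchanging
$u_0$ with each $u_i$, we see that $Ax$ is regular at $\lambda_0$, where
\[
A_{ij}=\frac{\theta(u_i-u_j+\lambda)}{\theta(u_j-u_i+\hbar)},\qquad
x_j=F(\hat u_j;\lambda)\prod_{i\ne j}\frac{\theta(u_j-u_i+\hbar)}{\theta(u_j-u_i)} .
\]
By Frobenius' formula for the elliptic Cauchy determinant, $\det A$ is
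$\theta(\lambda+\hbar)^m\theta(\lambda-m\hbar)$ times a nonzero function of $u$. So
we may assume that $\lambda_0=-\hbar$ or $\lambda_0=m\hbar$.

Suppose that $\lambda_0=-\hbar$. Then the leading Laurent coefficient $F_0\ne0$
satisfies
\[
\sum_jF_0(\hat u_j)\prod_{i\ne j}\frac{\theta(u_j-u_i+\hbar)}{\theta(u_j-u_i)}=0 .
\]
Let $l$ be maximal such that $F_0$ does not vanish identically when $l$ of its
arguments form a string $z,z+\hbar,\dots,z+(l-1)\hbar$. Put $u_i=z+i\hbar$ for
$0\le i\le l$, and take $z$ and the other $u_i$ generic. The terms with $j<l$ vanish
because of the factor $\theta(u_j-u_{j+1}+\hbar)$. The terms with $j>l$ vanish by
the maximality of $l$. The term with $j=l$ is not zero, a contradiction.

Hence $\lambda_0=m\hbar$. Here $\det A$ has a simple zero. So the pole of $F$ is
simple, and the kernel of $A$ is a line. The residue theorem for
\[
z\mapsto\frac{\theta(u_0-z+m\hbar)}{\theta(z-u_0+\hbar)}
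\prod_{i=0}^m\frac{\theta(z-u_i+\hbar)}{\theta(z-u_i)}
\]
gives $\sum_jC_j^+(m\hbar)=0$. So this line is spanned by the vector $x$ with $F$
replaced by $1$. It follows that $\rho(\psi)(\hat u_j)$ does not depend on $j$,
which means that $\rho(\psi)$ is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res}]
We may compute in the tensor product of Verma modules. Define $S(\lambda)$ by
$c(u_1)\cdots c(u_m)b(t_1)\cdots b(t_m)v_0=S(\lambda)v_0$. Up to a factor
independent of $\lambda$,
\[
\theta(\lambda)F_\Psi=S(\lambda+m\hbar)\,e^{\nu\lambda}
\prod_{j=1}^m\frac{\theta(\lambda+(j-1)\hbar)}{\theta(\lambda-j\hbar)} .
\]
Consider a matrix element in \eqref{verma} that changes the auxiliary weight from
$\alpha$ to $\alpha'$ and the weight in $V_\Lambda(z)$ from $h$ to $h'$. It is
$1$-periodic in $\lambda$. The shift by $\tau$ multiplies it by the exponential of
\[
\pi i\bigl[\eta(h+h')-\eta\Lambda(\alpha+\alpha')+(h'-h)(w-z)\bigr].
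\]
In the tensor product, let $h,h'$ be the total weights and $h_l,h_l'$ the weights in
the factors. By conservation of weight, the exponents add up to
\[
\pi i\Bigl[\eta(h+h')-4m\eta\alpha+(h'-h)w+\sum_l\gamma_l(h_l'-h_l)\Bigr]
\]
with constants $\gamma_l$. In each term of $S$, the contributions of $\alpha$ and of
the $\gamma_l$ cancel. We find
$S(\lambda+\tau)=e^{2\pi i(m^2\hbar+\sum u_j-\sum t_i)}S(\lambda)$. This gives the
multiplier $\chi_Q$.

Next we evaluate $c(u_1)\cdots c(u_m)\Psi$ at $\lambda=2m\hbar$. Moving the $c$'s to
the right by the commutation relations shows that, as a function of $\lambda$ and of
the weights $\Lambda_k$, it has poles only where $\lambda\in\hbar\Z+\Gamma$. So it
suffices to compute its value for generic $\Lambda_k$ with sum $2m$. For such
weights all matrix elements below are regular.

Split off the first tensor factor, so that $c=c\otimes a+d\otimes c$, and let $v_0'$
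be the highest weight vector of the other factors. For $0\le k<m$, consider the
coordinate of $c(u,(2m-k)\hbar)x$ along $e_k\otimes v_0'$. The operators on the
first factor are evaluated at $\lambda=(\Lambda_1-k)\hbar$. At this point
\eqref{verma} gives
\[
de_k=0,\qquad ce_{k+1}=\frac{\theta((k+1)\hbar)}{\theta(\hbar)}\,e_k .
\]
So this coordinate is $\theta((k+1)\hbar)/\theta(\hbar)$ times the coordinate of $x$
along $e_{k+1}\otimes v_0'$. Hence the value we want is
$\prod_{k=1}^m\theta(k\hbar)/\theta(\hbar)$ times the coordinate of $\Psi(m\hbar)$
along $e_m\otimes v_0'$. By \eqref{Phi}, that coordinate is
$\kappa^m\prod_i\pp(t_i)=\kappa^m\sigma$.
\end{proof}

\begin{thebibliography}{JLMT}

\bibitem[Ba1]{Ba1} R. J. Baxter, \emph{Eight-vertex model in lattice statistics and
one-dimensional anisotropic Heisenberg chain I--III}, Ann. Phys. 76 (1973), 1--71.

\bibitem[Ba2]{Ba2} R. J. Baxter, \emph{Completeness of the Bethe ansatz for the six
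and eight-vertex models}, J. Stat. Phys. 108 (2002), 1--48.

\bibitem[BC]{BC} S. Belliard and N. Cramp\'e, \emph{Heisenberg XXX model with general
boundaries: eigenvectors from algebraic Bethe ansatz}, SIGMA 9 (2013), 072.

\bibitem[BS]{BS} S. Belliard and N. Slavnov, \emph{Why scalar products in the
algebraic Bethe ansatz have determinant representation}, JHEP 10 (2019), 103.

\bibitem[CLV]{CLV} D. Chernyak, S. Leurent and D. Volin, \emph{Completeness of
Wronskian Bethe equations for rational $\mathfrak{gl}_{m|n}$ spin chains}, Commun.
Math. Phys. 391 (2022), 969--1045.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique III$_1$}, Publ. Math. IH\'ES 11 (1961).

\bibitem[FO]{FO} B. Feigin and A. Odesskii, \emph{A family of elliptic algebras},
Int. Math. Res. Not. (1997), 531--539.

\bibitem[FS]{FS} G. Felder and A. Schorr, \emph{Separation of variables for quantum
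integrable systems on elliptic curves}, arXiv:math/9905072.

\bibitem[FTV]{FTV} G. Felder, V. Tarasov and A. Varchenko, \emph{Solutions of the
elliptic qKZB equations and Bethe ansatz I}, Amer. Math. Soc. Transl. (2) 180
(1997), 45--76.

\bibitem[FV1]{FV1} G. Felder and A. Varchenko, \emph{On representations of the
elliptic quantum group $E_{\tau,\eta}(sl_2)$}, arXiv:q-alg/9601003.

\bibitem[FV2]{FV2} G. Felder and A. Varchenko, \emph{Algebraic Bethe ansatz for the
elliptic quantum group $E_{\tau,\eta}(sl_2)$}, Nucl. Phys. B 480 (1996), 485--503,
arXiv:q-alg/9605024.

\bibitem[Ga]{Ga} W. Galleas, \emph{Scalar product of Bethe vectors from functional
equations}, Commun. Math. Phys. 329 (2014), 141--155.

\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic
geometry}, Wiley, 1978.

\bibitem[JLMT]{JLMT} Y. Jiang, Y.-C. Liu, Y. Miao and Z.-X. Tan, \emph{Complete
spectrum of the XYZ spin chain from a $Q$-system}, arXiv:2612.10846.

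\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Bethe algebra of
homogeneous XXX Heisenberg model has simple spectrum}, Commun. Math. Phys. 288
(2009), 1--42.

\bibitem[NT]{NT} G. Niccoli and V. Terras, \emph{The 8-vertex model with
quasi-periodic boundary conditions}, J. Phys. A 49 (2016), 044001.

\bibitem[NW]{NW} R. Nepomechie and C. Wang, \emph{Twisting singular solutions of
Bethe's equations}, J. Phys. A 47 (2014), 505004.

\bibitem[SZZ]{SZZ} N. Slavnov, A. Zabrodin and A. Zotov, \emph{Scalar products of
Bethe vectors in the 8-vertex model}, JHEP 06 (2020), 123.

\bibitem[TF]{TF} L. Takhtajan and L. Faddeev, \emph{The quantum method of the inverse
problem and the Heisenberg XYZ model}, Russian Math. Surveys 34:5 (1979), 11--68.

\bibitem[ThV]{ThV} D. Thompson and A. Varchenko, \emph{Dynamical elliptic Bethe
algebra, KZB eigenfunctions, and theta-polynomials}, arXiv:1810.09001.

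\bibitem[TV]{TV} V. Tarasov and A. Varchenko, \emph{Bases of Bethe vectors and
difference equations with regular singular points}, arXiv:q-alg/9504011.

\end{thebibliography}
\end{document}
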